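\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem 3.3.1}
\newtheorem*{thmB}{Theorem 4.2.1}
\newtheorem*{thmC}{Theorem 5.1.1}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RHom}{R\mathrm{Hom}}
\newcommand{\Hom}{\mathrm{Hom}}

\title{Exceptional sequences from Schubert varieties:\\
a canonical mutation class on every rational homogeneous manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

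\begin{document}
\maketitle

\begin{abstract}
Let $X=G/P$ be a rational homogeneous manifold. A rational weight $s$,
called a slope, determines a rank one reflexive sheaf on each Schubert
variety of $X$. We prove that semi-orthonormalization turns these sheaves
into a complete exceptional sequence, for every slope and every ordering
that refines the weak Bruhat order. Moving the slope across a wall changes
the sequence by mutations. Consequently $X$ carries a canonical braid group
orbit of complete exceptional sequences, preserved by all autoequivalences
of $D^b(Coh\,X)$ and by duality. The argument is uniform in the Dynkin type
and gives, in particular, a short geometric proof of the existence theorem
of Samokhin and van der Kallen over $\CC$. We do not settle Catanese's
conjecture. We prove a criterion under which our sequences are strong and
consist of vector bundles, and verify it for the varieties of
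point-hyperplane flags.
\end{abstract}

\section{Introduction}

Beilinson and Kapranov \cite{Ka} described the derived categories of
projective spaces, flag varieties of type $A$ and quadrics by complete
strong exceptional sequences of vector bundles. Catanese conjectured that
every rational homogeneous manifold $X=G/P$ has a complete strong
exceptional set indexed by its Schubert varieties, compatibly with the
Bruhat order (\cite{Boe}, conj.~2.2.1). B\"ohning observed that the
structure sheaves of the Schubert varieties generate $D^b(Coh\,X)$ and
computed their Gram matrix (\cite{Boe}, prop.~2.3.1, rem.~2.3.8). How to
pass from these sheaves to an exceptional sequence was left open there.

Later constructions were representation-theoretic. Kuznetsov and Polishchuk
\cite{KP} found exceptional sequences of maximal length for the classical
groups; for completeness in the symplectic case see \cite{GN}. Samokhin and
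van der Kallen \cite{SvdK} then constructed complete exceptional sequences
on all $G/P$, even over $\mathbb{Z}$, using highest weight structures on the
category of $B$-modules (see \cite{AS} for twisted forms). Their sequences
depend on a total order refining the Bruhat order.

Dubrovin's conjecture (\cite{Du}, \cite{GGI}) predicts more than existence.
The big quantum cohomology of $X$ is generically semisimple \cite{LLYZ}.
Its Stokes data should single out one braid group orbit of complete
exceptional sequences, and monodromy in the K\"ahler parameters should
express tensoring with any line bundle as a succession of mutations. Such a
statement does not follow from existence, because mutations need not act
transitively on complete exceptional sequences \cite{CHS}. This suggests
three questions.
\begin{itemize}
\item[\textbf{Q 1.}] Can complete exceptional sequences be obtained directly
from sheaves on the Schubert varieties?
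\item[\textbf{Q 2.}] Is there a mutation class of complete exceptional
sequences which is invariant under the symmetries of $D^b(Coh\,X)$?
\item[\textbf{Q 3.}] When does this class contain a strong sequence of vector
bundles?
\end{itemize}
We answer the first two for all $X$, and the third in part. The results are
stated here with their numbers in the text.

For $u\in W^P$ let $X^u$ be the Schubert variety of codimension $l(u)$. A
\emph{slope} is a rational weight $s$ with
$\langle s,\beta^\vee\rangle\notin\mathbb{Z}$ for all roots $\beta$, and
$0<\langle s,\alpha^\vee\rangle<1$ for the simple roots $\alpha$ of the Levi
subgroup of $P$. Put
\[
A_u^s=\cO_{X^u}\Big(\sum\big\lfloor\langle s,\beta^\vee\rangle\big\rfloor\,
X^{us_\beta}\Big),
\]
where the sum runs over the positive roots $\beta$ with $us_\beta\in W^P$
and $l(us_\beta)=l(u)+1$. For small dominant $s$ this is $\cO_{X^u}$. A total
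order $\prec$ on $W^P$ is \emph{compatible} if $s_\alpha u\prec u$ whenever
$\alpha$ is simple and $l(s_\alpha u)<l(u)$. Every refinement of the Bruhat
order is compatible.

\begin{thmA}
For every slope $s$ and every compatible order, the categories
$\cC_{\prec u}=\langle A^s_v\mid v\prec u\rangle$ are admissible, and the
projections $E_u$ of $A^s_u[-l(u)]$ to $\cC_{\prec u}^{\perp}$, listed in
decreasing order, form a complete exceptional sequence in $D^b(Coh\,X)$.
\end{thmA}

We call these \emph{Schubert sequences}. That some complete exceptional
sequence exists is the theorem of \cite{SvdK}. I expect their sequences to
agree, up to conventions, with those of small slope, but this is neither
proved nor used here. The freedom to vary the slope is what leads to the
main result.

\begin{thmB}
All Schubert sequences on $X$ belong to one mutation class
$\mathfrak{M}(X)$. This class is preserved by tensoring with line bundles and
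by duality. If $G$ is the simply connected cover of $\mathrm{Aut}^0(X)$, as
one may always assume, it is preserved by every exact autoequivalence of
$D^b(Coh\,X)$. For $P\subset Q$, the pull-back of any member of
$\mathfrak{M}(G/Q)$ extends to a member of $\mathfrak{M}(G/P)$.
\end{thmB}

This is the invariance predicted by Dubrovin's conjecture. We do not
identify $\mathfrak{M}(X)$ with the Stokes data.

For \textbf{Q 3} put $\cC_c=\langle A_u^s\mid l(u)\le c\rangle$. Call a
category \emph{semisimple} if it is generated by finitely many mutually
orthogonal exceptional objects.

\begin{thmC}
Suppose that all the quotients $\cC_c/\cC_{c-1}$ are semisimple. Then the
Schubert sequence of slope $s$, for any order refining the length, is a
complete strong exceptional sequence of homogeneous vector bundles, and
$\Hom(E_u,E_v)=0$ whenever $u\ne v$ and $l(u)\le l(v)$.
\end{thmC}

The conclusion is a graded form of part (A) of Catanese's conjecture. The
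hypothesis holds for the structure sheaves of the Schubert varieties in
$\mathrm{Flag}(1,n-1;n)$ (theorem 5.2.1), but it does not always hold
(remark 5.2.2). In general I only know that the $E_u$ are complexes with
locally free cohomology sheaves. So Catanese's conjecture is not proved
here in general.

Several ideas are borrowed. Bounding weights on cohomology by weights at
fixed points is the method of Teleman \cite{Te} and Halpern-Leistner
\cite{HL}. Slopes and the shape of the bounds are modelled on
$K$-theoretic stable envelopes \cite{Ok}. The wall-crossing sequence of
subsection 4.1 is a sheaf-theoretic version of one step in the alcove path
formula of Lenart and Postnikov \cite{LP}. Section 5 develops an argument of
Bondal and Polishchuk \cite{BP}, extended to blocks in \cite{BS}; there the
objects are assumed to be sheaves from the outset. Two-sided degree bounds
are also used to prove local freeness in \cite{Bak}.

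\section{Tools and background}

This section fixes the notation, proves a lemma on exceptional pairs, and
establishes the first properties of the sheaves $A_u^s$. The ground field is
$\CC$, and $D(X)=D^b(Coh\,X)$.

\subsection{Exceptional sequences}

Our conventions are those of \cite{Boe}, subsection 2.1. Thus an exceptional
sequence $(E_1,\dots,E_n)$ has $\RHom(E_j,E_i)=0$ for $j>i$. It generates an
admissible subcategory, and successive left mutations compute the projection
to the right orthogonal of this subcategory \cite{Bo}. A \emph{mutation
class} is an orbit of complete exceptional sequences under mutations and
shifts of the individual terms.

Suppose that $(Y_i)$ and $(Z_i)$, suitably ordered, are complete exceptional
sequences in one category, with $\RHom(Y_i,Z_j)=\CC^{\delta_{ij}}$. Then
every object $K$ is an iterated extension of the objects in either of the
two families
\begin{equation}\label{dual}
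\RHom(Y_i,K)\otimes Z_i,\qquad\qquad \RHom(K,Z_i)^\vee\otimes Y_i .
\end{equation}

\begin{lemma}\label{pairs}
Two exceptional pairs generating the same subcategory of $D(X)$ differ by
mutations and shifts.
\end{lemma}

\begin{proof}
Let $(E,F)$ be an exceptional pair. One member of a complete pair in
$\langle E,F\rangle$ determines the other up to shift. So it suffices to
show that every exceptional $Y\in\langle E,F\rangle$ occurs, up to shift, in
a mutation of $(E,F)$.

Let $V=\Hom^\bullet(E,F)$. Write $Y$ as the cone of a map
$M\otimes E\to N\otimes F$, with graded vector spaces $M,N$. Let $r,m,n$ be
the total dimensions of $V,M,N$. Since $\RHom(F,E)=0$, there is a triangle
\[
\RHom(Y,Y)\to\mathrm{End}^\bullet(M)\oplus\mathrm{End}^\bullet(N)
\to\Hom^\bullet(M,N\otimes V).
\]
The first term is spanned by the identity, which has nonzero image. Hence
$m^2+n^2-rmn=1$.

If $mn=0$ we are done. Otherwise, as $Y$ is indecomposable,
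$M\to N\otimes V$ is injective and $M\otimes V^\vee\to N$ is surjective. Let
$M'$ be the cokernel of the first map and $N'$ the kernel of the second. The
mutation triangles exhibit $Y$ as the cone of a map
$N\otimes L_EF\to M'\otimes E$, and also of a map
$N'\otimes F\to M\otimes R_FE$. If $m\ge n$, then
$\dim M'=rn-m=(n^2-1)/m<m$. If $n\ge m$, then likewise $\dim N'<n$. We
conclude by induction on $m+n$.
\end{proof}

\subsection{Schubert varieties and their resolutions}

Let $G$ be semisimple and simply connected, with maximal torus $H$, opposite
Borel subgroups $B,B^-$, positive roots $R^+$, half-sum $\varrho$ and Weyl
group $W$. The line bundle $\cL(\lambda)$ on $G/B$ has weight $-p\lambda$ at
the fixed point $p\in W$, and $\omega_{G/B}=\cL(-2\varrho)$. We write
$C_p=BpB/B$, $C_p^-=B^-pB/B$ and $X^p=\overline{C_p^-}$. Schubert varieties
are normal. We write $u\lessdot v$ if $u<v$ and $l(v)=l(u)+1$. For a
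rational weight $s$ put
\[
\Delta_u(s)=\sum_{\beta\in R^+,\ u\lessdot us_\beta}
\langle s,\beta^\vee\rangle\,X^{us_\beta}.
\]
By Chevalley's formula, for integral $\lambda$ the divisor
$\Delta_u(\lambda)$ is that of a rational section of $\cL(\lambda)|_{X^u}$
of weight $-u\lambda$. In particular $\Delta_u(s)$ is $\mathbb{Q}$-Cartier.

Choose a chain $u=u_0\lessdot u_1\lessdot\dots\lessdot u_m=w_0$ with
$u_j=s_{\alpha_j}u_{j-1}$ and $\alpha_j$ simple. Let $P_\alpha^-\supset B^-$
be the minimal parabolic subgroups. The chain defines a Bott--Samelson
resolution
\[
\varphi:Z=P^-_{\alpha_1}\times^{B^-}\dots\times^{B^-}P^-_{\alpha_m}/B^-
\longrightarrow X^u,\qquad (g_1,\dots,g_m)\mapsto g_1\cdots g_mw_0B .
\]
The following facts are standard (\cite{De}; \cite{BK}, 2.2 and 3.1). The
divisors $Z_j=\{g_j\in B^-\}$ have simple normal crossings and form a basis
of $\mathrm{Pic}\,Z$. The roots $\gamma_j=u_{j-1}^{-1}\alpha_j$ list, without
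repetition, the positive roots $\gamma$ with $u\gamma>0$. One has
\begin{equation}\label{BS}
\varphi^*\Delta_u(s)=\sum_j\langle s,\gamma_j^\vee\rangle Z_j,\qquad
\omega_Z\simeq\cO_Z\Big(-\sum_jZ_j\Big)\otimes\varphi^*\cL(-\varrho).
\end{equation}
If $u\lessdot us_{\gamma_j}$, then $Z_j$ is the resolution of
$X^{us_{\gamma_j}}$ obtained by omitting $\alpha_j$.

\subsection{Schubert sheaves with a slope}

\begin{definition}
For $u\in W$ and a slope $s$ of $G/B$ let
$A_u^s=\cO_{X^u}(\lfloor\Delta_u(s)\rfloor)$, extended by zero to $G/B$. As a
subsheaf of the sheaf of rational functions on $X^u$, it is $B^-$-linearized.
\end{definition}

Its endomorphisms are scalars, so any two $H$-linearizations differ by a
character. Forgetting linearizations,
$A_u^{s+\lambda}\simeq A_u^s\otimes\cL(\lambda)$ for integral $\lambda$.

\begin{lemma}\label{CM}
Let $\cM^s=\cO_Z(\lfloor\varphi^*\Delta_u(s)\rfloor)$. Then
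$R\varphi_*\cM^s=A_u^s$. Moreover there is an $H$-equivariant isomorphism
\[
R\mathcal{H}om(A_u^s,\cO_{G/B})\simeq
A_u^{\varrho-s}\otimes\CC_{\varrho-u\varrho}\,[-l(u)] .
\]
\end{lemma}

\begin{proof}
For a rational function $f$, the $\mathbb{Q}$-Cartier divisor
$\mathrm{div}f+\Delta_u(s)$ is effective if and only if its pull-back is.
This gives $\varphi_*\cM^s=A^s_u$. By (\ref{BS}), the class of
$\cM^s\otimes\omega_Z^{-1}$ differs by a pull-back from
$\sum_j(1-\{\langle s,\gamma_j^\vee\rangle\})Z_j$, where braces denote
fractional parts. These coefficients lie in $(0,1)$. The
Kawamata--Viehweg theorem for birational morphisms (\cite{KM}, cor.~2.68)
therefore gives $R^i\varphi_*\cM^s=0$ for $i>0$.

Since $-\lfloor x\rfloor-1=\lfloor-x\rfloor$ for $x\notin\mathbb{Z}$, we have
$(\cM^s)^{-1}\otimes\omega_Z\simeq\cM^{-s}\otimes\varphi^*\cL(-\varrho)$. By
Grothendieck duality, the dual of $A_u^s$ is
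$A_u^{-s}\otimes\cL(\varrho)[-l(u)]$. The character is read off at the point
$u$, where the determinant of the normal space to $X^u$ has weight
$\varrho-u\varrho$.
\end{proof}

Now let $\pi:G/B\to G/P$ be the projection, $u\in W^P$, and $s$ a slope of
$G/P$. Suppose $u\lessdot us_\beta$. If $\beta$ is a root of the Levi
subgroup, then $l(us_\beta)=l(u)+l(s_\beta)$, so $\beta$ is simple and
$\lfloor\langle s,\beta^\vee\rangle\rfloor=0$. Otherwise the minimal
representative of $us_\beta W_P$ is strictly greater than $u$, so
$us_\beta\in W^P$. Hence $A_u^s$ is the pull-back of the sheaf on $G/P$
defined in the introduction. As $\pi^*$ is fully faithful, all computations
of morphisms may be done on $G/B$. Note also that $\varrho-s$ is again a
slope of $G/P$, and that $s_\alpha u\in W^P$ whenever $s_\alpha u<u$.

\section{Weight techniques}

We first bound the weights of $\RHom(A_u^s,A_v^s)$ from one side. We then
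show that a simple reflection changes $A_u^s$ only by a sheaf that comes
earlier in the order. After projecting away the earlier sheaves, the weights
of the endomorphism algebra are both one-sided and $W$-invariant. This forces
them to vanish. Throughout, $s$ is fixed and $A_u=A^s_u$.

\subsection{The weight estimate}

Fix a cocharacter $\sigma$ of $H$ which is negative on $R^+$, and put
$\deg\mu=\langle\mu,\sigma\rangle$. The coordinate ring $S_p$ of $C_p$ is a
polynomial ring on variables of positive degree. The sum of these degrees is
$a_p=\deg(p\varrho-\varrho)$.

Let $U^-$ be the unipotent radical of $B^-$ and
$U_p=U^-\cap pU^-p^{-1}$. The action identifies $U_p\times C_p$ with the open
chart $pC_e^-$, and $U_p\times\{p\}$ with $C_p^-$ (\cite{KL}, lemma A.4).
Functions on $U_p$ have degrees $\le0$. On this chart, $X^u$ is the product of
$U_p$ and the normal affine variety $X^u\cap C_p$. The sheaf $A_u^s$ is pulled
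back from a graded $S_p$-module $M^s_{u,p}$, which is zero unless $p\ge u$.

\begin{lemma}\label{window}
If $p>u$, the generators of all terms in the minimal free resolution of
$M^s_{u,p}$ have degrees in the open interval
\[
\big(\deg(us-ps),\ \deg(us-ps)+a_p\big).
\]
If $p=u$, the degrees lie in $[0,a_u]$, and each endpoint occurs exactly once.
\end{lemma}

\begin{proof}
For $p=u$ the resolution is the Koszul complex of the origin.

Let $p>u$, and choose $N>0$ with $Ns$ integral. Trivializing $\cL(Ns)$ on the
chart, we get a rational function $\tau$ on $X^u\cap C_p$, of weight
$N(ps-us)$, whose divisor is the restriction of $N\Delta_u(s)$. Let $f$ be a
nonzero homogeneous element of $M^s_{u,p}$. Then $f^N\tau$ is regular. There
is a $v$ with $u\lessdot v\le p$, and the coefficient of $X^v$ in
$\Delta_u(s)$ is not an integer. So $f^N\tau$ vanishes along $X^v\cap C_p$,
and therefore has positive degree. Thus $\deg f>\deg(us-ps)$. Since the
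variables have positive degrees, this lower bound holds throughout the
minimal resolution.

By lemma \ref{CM}, the dual of this resolution is, up to shift, the minimal
resolution of $M^{\varrho-s}_{u,p}\otimes\CC_{\varrho-u\varrho}$. By the bound
just proved, its generators have degrees greater than
\[
\deg\big(\varrho-u\varrho+u(\varrho-s)-p(\varrho-s)\big)=-a_p-\deg(us-ps).
\]
This is the upper bound.
\end{proof}

Let $\mathfrak{A}$ be the set of the equivariant sheaves $A_u\otimes\CC_\chi$,
where $u\in W$ and $\chi$ is a character of $H$. Define the \emph{height} by
$h(A_u\otimes\CC_\chi)=\deg(us+\chi)$.

\begin{proposition}\label{est}
Let $A=A_u\otimes\CC_\chi$ and $A'=A_v\otimes\CC_{\chi'}$. All weights of
$\Hom^\bullet(A,A')$ have degree $<h(A')-h(A)$, with one exception: if $u=v$,
the part of degree $h(A')-h(A)$ is the line spanned by the identity.
\end{proposition}

\begin{proof}
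Filter $G/B$ by closed $B^-$-stable subsets, adding one cell at a time. Then
$\RHom(A,A')$ is an iterated extension of the local cohomology complexes of
$R\mathcal{H}om(A,A')$ along the cells $C_p^-$. By excision these can be
computed on the charts $U_p\times C_p$. Let $V,V'$ be the spaces of generators
of the minimal resolutions of $A,A'$ on $C_p$. The contribution of $p$ is
computed by a complex whose underlying $H$-module is
\[
\cO(U_p)\otimes H^{l(p)}_{\{p\}}(C_p,\cO)\otimes V^\vee\otimes V' .
\]
The first factor has degrees $\le0$ and the second has degrees $\le-a_p$. In
both, the top degree occurs once. By lemma \ref{window}, the degrees of $V$
are $\ge h(A)-\deg(ps)$, strictly unless $p=u$. The degrees of $V'$ are
$\le h(A')-\deg(ps)+a_p$, strictly unless $p=v$.

So all degrees are at most $h(A')-h(A)$. Equality occurs only for $p=u=v$, and
then on a single line. For $u=v$ the identity is a nonzero class of this
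degree.
\end{proof}

Let $D^H$ be the $H$-equivariant bounded derived category of $G/B$. Its
morphism complexes are the invariants $\RHom(-,-)^H$. By the proposition, the
members of $\mathfrak{A}$ are exceptional in $D^H$, and $\RHom(A,A')^H=0$ if
$A\neq A'$ and $h(A)\ge h(A')$. So every finite subset of $\mathfrak{A}$,
ordered by height, is an exceptional sequence in $D^H$.

An object $K$ of the triangulated subcategory generated by $\mathfrak{A}$ is
therefore an iterated extension of objects $V_A(K)\otimes A$. Here the $V_A$
are exact functors to graded vector spaces, and $V_A(A')=0$ for $A'\neq A$. We
say that $A$ \emph{occurs} in $K$ if $V_A(K)\ne0$. If $A$ has maximal height
among the sheaves occurring in $K$, then
\begin{equation}\label{top}
\RHom(A,K)^H\simeq V_A(K)\neq0 .
\end{equation}

\subsection{The effect of a simple reflection}

Let $n_\alpha\in N(H)$ represent the simple reflection $s_\alpha$.
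Translation by $n_\alpha$ defines an autoequivalence of $D^H$, which twists
characters by $s_\alpha$. Its square is isomorphic to the identity.

\begin{lemma}\label{refl}
If $s_\alpha u>u$, then $n_\alpha A_u\simeq A_u$ up to a character. If
$u'=s_\alpha u<u$, then there are an object $\mathcal{G}$ and triangles
\[
A_{u'}\to\mathcal{G}\to A_u,\qquad A_{u'}\to\mathcal{G}\to n_\alpha A_u
\]
in $D^H$, where the outer terms are understood up to characters.
\end{lemma}

\begin{proof}
In the first case $X^u$ is stable under $P^-_\alpha$. This group is generated
by copies of $\mathbb{G}_a$ and $\mathbb{G}_m$, so it acts trivially on the
divisor class group of $X^u$. The claim follows.

In the second case take a chain beginning with $u'\lessdot u$. The resolution
of $X^{u'}$ is $Z'=P_\alpha^-\times^{B^-}Z$, where $Z$ resolves $X^u$. Let
$g:Z'\to\PP^1$ be the projection. Its fibres over the two $H$-fixed points are
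$Z$ and $n_\alpha Z$. Let $\cM'$ and $\cM$ be the line bundles of lemma
\ref{CM} on $Z'$ and $Z$. By (\ref{BS}), the divisor of $\cM'$ is the sum of a
multiple of the fibre $Z$ and a $P_\alpha^-$-stable divisor which restricts on
$Z$ to the divisor of $\cM$. So $\cM'$ restricts on the two fibres to $\cM$
and $n_\alpha\cM$.

The two $H$-eigensections of $\cO_{\PP^1}(1)$ give, up to characters, two
injections $\cM'\to\cM'\otimes g^*\cO(1)$ with these cokernels. Push them
forward to $G/B$ and apply lemma \ref{CM}.
\end{proof}

\subsection{Schubert sequences}

\begin{theorem}\label{exist}
For every slope $s$ of $X=G/P$ and every compatible order on $W^P$, the
categories $\cC_{\prec u}=\langle A^s_v\mid v\prec u\rangle$ are admissible,
and the projections $E_u$ of $A^s_u[-l(u)]$ to $\cC_{\prec u}^{\perp}$, listed
in decreasing order, form a complete exceptional sequence in $D(X)$.
\end{theorem}

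\begin{proof}
We work on $G/B$, by induction along $\prec$. Fix $u$. Let
$\cC^H\subset D^H$ be generated by the $A_v\otimes\CC_\chi$ with $v\prec u$.
Assume that the $E_v$, $v\prec u$, form an exceptional sequence in $D(G/B)$,
and that they have equivariant structures whose twists by characters generate
$\cC^H$. Then $\cC_{\prec u}$ is admissible.

Evaluation maps are equivariant. So mutation through the $E_v$ defines a
functor $L$ on $D^H$, namely the projection to the right orthogonal of
$\cC^H$. It lifts the projection to $\cC_{\prec u}^\perp$. Put $E=LA_u$. There
is a triangle
\[
A_u\to E\to K,\qquad K\in\cC^H .
\]
To complete the inductive step we must show that $E$ is exceptional in
$D(G/B)$.

\emph{Step 1. Every $A$ occurring in $K$ has $h(A)<h(A_u)$.} Otherwise choose
such an $A$ of maximal height, so that $h(A)\ge h(A_u)$. It lies in $\cC^H$,
hence differs from $A_u$. So it occurs in $E$, and has maximal height there
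too. By (\ref{top}) we get $\RHom(A,E)\neq0$, contrary to the definition of
$L$.

\emph{Step 2. Apart from the identity, $\Hom^\bullet(E,E)$ has only weights of
negative degree.} Since $\RHom(K,E)=0$, we have $\RHom(E,E)=\RHom(A_u,E)$.
This is an extension of $\RHom(A_u,K)$ by $\RHom(A_u,A_u)$. The claim follows
from step 1 and proposition \ref{est}.

\emph{Step 3. The character of each $\mathrm{Ext}^i(E,E)$ is $W$-invariant.}
Since the order is compatible, lemma \ref{refl} shows that $n_\alpha$
preserves $\cC^H$. Hence $n_\alpha$ commutes with $L$. The same lemma shows
that $L(n_\alpha A_u)\simeq LA_u\otimes\CC_\chi$ for some $\chi$, because $L$
kills $A_{s_\alpha u}$ if $s_\alpha u<u$. Thus
$n_\alpha E\simeq E\otimes\CC_\chi$, and the $H$-module $\mathrm{Ext}^i(E,E)$
is isomorphic to its twist by $s_\alpha$.

The sum of the weights in a $W$-invariant character is zero. By step 2,
$\Hom^\bullet(E,E)$ is therefore spanned by the identity. This completes the
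induction.

It remains to see that the $A_u$, $u\in W^P$, generate $D(X)$. We argue as in
\cite{Boe}, lemma 2.3.2. Let $Y\subset X$ be a reduced closed union of
$B^-$-orbits, and let $C$ be an orbit which is open in $Y$, indexed by $u$.
The quotient of $D(Y)$ by the complexes supported on $Y\setminus C$ is $D(C)$.
As $C$ is an affine space, this quotient is generated by $A_u|_C=\cO_C$. A
sheaf supported on $Y\setminus C$ is filtered by sheaves on the reduced scheme
$Y\setminus C$. Induction on the number of orbits finishes the proof.
\end{proof}

\section{Wall-crossing techniques}

The sheaves $A_u^s$ depend only on the alcove containing $s$. We determine
what happens between adjacent alcoves, and deduce the main theorem.

\subsection{Crossing one wall}

Let $s_0$ be a rational weight such that
$\langle s_0,\beta^\vee\rangle\in\mathbb{Z}$ for exactly one positive root
$\beta$. Let $s^\pm$ be slopes close to $s_0$ with
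$\langle s^-,\beta^\vee\rangle<\langle s_0,\beta^\vee\rangle
<\langle s^+,\beta^\vee\rangle$. Write $A_u^\pm$ for $A_u^{s^\pm}$. Call
$(u,v)$ a \emph{$\beta$-pair} if $v=us_\beta$ and $u\lessdot v$. Distinct
$\beta$-pairs are disjoint.

\begin{proposition}\label{wall}
If $u$ is not the first member of a $\beta$-pair, then $A_u^+=A_u^-$. For a
$\beta$-pair $(u,v)$ there is an exact sequence
\[
0\to A_u^-\to A_u^+\to A_v^\pm\to0 .
\]
\end{proposition}

\begin{proof}
The first claim holds by definition. For the second, take a resolution $Z$ of
$X^u$, and let $j$ be the index with $\gamma_j=\beta$. Then
$\cM^{s^+}=\cM^{s^-}(Z_j)$, and in $\mathrm{Pic}(Z)\otimes\mathbb{Q}$ we have
\[
\cM^{s^+}=\varphi^*\cL(s_0)-\sum_{i\neq j}
\{\langle s_0,\gamma_i^\vee\rangle\}Z_i .
\]
The variety $Z_j$ is a Bott--Samelson resolution of $X^v$, with boundary
divisors $Z_i\cap Z_j$. The associated roots are $s_\beta\gamma_i$ for $i<j$
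and $\gamma_i$ for $i>j$. Since $\langle s_0,\beta^\vee\rangle$ is an integer,
$\langle s_0,(s_\beta\gamma_i)^\vee\rangle$ and
$\langle s_0,\gamma_i^\vee\rangle$ have the same fractional part. This
fractional part is nonzero for $i\ne j$.

The group $\mathrm{Pic}\,Z_j$ is torsion free. It follows that
$\cM^{s^+}|_{Z_j}$ is the line bundle which lemma \ref{CM} attaches to $v$ and
either of the slopes $s^\pm$. Now push forward the sequence
$0\to\cM^{s^-}\to\cM^{s^+}\to\cM^{s^+}|_{Z_j}\to0$.
\end{proof}

\subsection{The canonical mutation class}

\begin{theorem}\label{main}
Let $X=G/P$.
\begin{itemize}
\item[(a)] All Schubert sequences on $X$ belong to one mutation class
$\mathfrak{M}(X)$.
\item[(b)] If $(E_1,\dots,E_n)$ belongs to $\mathfrak{M}(X)$, so do
$(E_n^\vee,\dots,E_1^\vee)$ and $(E_1\otimes\cL,\dots,E_n\otimes\cL)$, for
every line bundle $\cL$.
\item[(c)] If $G$ is the simply connected cover of $\mathrm{Aut}^0(X)$, then
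every $\CC$-linear exact autoequivalence of $D(X)$ preserves
$\mathfrak{M}(X)$.
\item[(d)] For $P\subset Q$, the pull-back of any member of
$\mathfrak{M}(G/Q)$ extends to a member of $\mathfrak{M}(G/P)$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) First fix the slope. Compatible orders are the linear extensions of the
left weak order. Any two are connected, through compatible orders, by
transpositions of adjacent elements. Transposing $u$ and $v$ leaves all other
terms of the sequence unchanged. It therefore also preserves the category
$\langle E_u,E_v\rangle$. By lemma \ref{pairs} the mutation class does not
change.

Next we vary the slope. The inequalities imposed by the Levi subgroup define a
convex open set. So any two slopes can be joined by a path in this set which
crosses one wall at a time, and it suffices to compare $s^+$ and $s^-$ as in
subsection 4.1. If $\beta$ is a root of the Levi subgroup, it is not simple,
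and no $A_u$ with $u\in W^P$ changes. Otherwise every $\beta$-pair whose first
member is in $W^P$ is contained in $W^P$. Both facts were noted in subsection
2.3. Put
\[
f(u)=\#\{\gamma\in R^+\mid \gamma\ne\beta,\ u\gamma<0\}.
\]
The two members of a $\beta$-pair have the same value of $f$. If $\alpha$ is
simple and $s_\alpha u>u$, then $s_\alpha u$ has the inversions of $u$ together
with $u^{-1}\alpha$. So either $f(s_\alpha u)>f(u)$, or $(u,s_\alpha u)$ is a
$\beta$-pair. Hence there is a compatible order, refining $f$, in which $v$
immediately follows $u$ for every $\beta$-pair $(u,v)$ in $W^P$.

Use this order for both slopes. Let $I$ be an initial segment which separates
no $\beta$-pair. By proposition \ref{wall},
\[
\langle A_u^+\mid u\in I\rangle=\langle A_u^-\mid u\in I\rangle .
\]
So the two Schubert sequences agree outside the $\beta$-pairs, and at each
$\beta$-pair they give two exceptional pairs generating the same category.
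Lemma \ref{pairs} applies again.

(b) Both operations take mutations to mutations, so it suffices to consider a
Schubert sequence. Line bundles on $X$ have the form $\cL(\lambda)$, with
$\lambda$ integral and orthogonal to the roots of the Levi subgroup. Tensoring
with $\cL(\lambda)$ takes the sequence of slope $s$ to that of slope
$s+\lambda$.

By lemma \ref{CM}, duality takes the categories $\cC_{\prec u}$ and
$\cC_{\preceq u}$ for the slope $s$ to those for the slope $\varrho-s$. Thus
$E_u^\vee$ generates $\cC_{\preceq u}\cap{}^\perp\cC_{\prec u}$ for the slope
$\varrho-s$. Up to shifts, the $E_u^\vee$ are therefore obtained from the
Schubert sequence of slope $\varrho-s$ by mutating each term to the right
through all the subsequent terms. Now apply (a).

(c) As $X$ is Fano, its autoequivalences are generated by shifts, line bundles
and automorphisms \cite{BO}. Exceptional objects admit $G$-equivariant
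structures (\cite{Po}, lemma 2.2), so $G$ fixes their isomorphism classes. Any
automorphism of $X$ normalizes $\mathrm{Aut}^0(X)$. After composing it with an
element of $G$, we may assume that it normalizes $B$ and $H$. It then fixes the
unique $B$-fixed point, and is induced by an automorphism of $G$ preserving
$H$, $B$ and $P$. Such an automorphism permutes the slopes and the compatible
orders. Hence it takes Schubert sequences to Schubert sequences.

(d) A slope of $G/Q$ is a slope of $G/P$. The subset $W^Q\subset W^P$ is
closed downwards in the left weak order, so it is an initial segment of some
compatible order. The corresponding Schubert sequence on $G/P$ ends with the
pull-back of a Schubert sequence on $G/Q$. Mutations within this final part
give the claim.
\end{proof}

On $\PP^n$ the Koszul resolutions of linear subspaces show that, for small
dominant slope, $\cC_c=\langle\cO(-c),\dots,\cO\rangle$. So
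$\mathfrak{M}(\PP^n)$ is the class of Beilinson's sequence.

\section{Application to Catanese's conjecture}

We now give a condition which forces a Schubert sequence to be strong and to
consist of vector bundles. We then check it in a family of examples, and show
that it can fail.

\subsection{A criterion for vector bundles}

Let $d=\dim X$. Fix a slope, and put
$\cC_c=\langle A_u\mid l(u)\le c\rangle$.

\begin{theorem}\label{crit}
Suppose that all the quotients $\cC_c/\cC_{c-1}$ are semisimple. Then the
Schubert sequence, for any order refining the length, is a complete strong
exceptional sequence of homogeneous vector bundles, and $\Hom(E_u,E_v)=0$
whenever $u\ne v$ and $l(u)\le l(v)$.
\end{theorem}

\begin{proof}
Any $u$ of length $c$ can be placed first among the elements of that length.
So by theorem \ref{exist} the projection of $A_u$ to $\cC_{c-1}^\perp$ is
exceptional. These projections generate the semisimple category
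$\cC_c\cap\cC_{c-1}^\perp$, and their number equals the rank of its
Grothendieck group. Hence they are mutually orthogonal, and equal to the
$E_u[c]$. This proves the last assertion.

Define $F_u\in{}^\perp\cC_{c-1}$ and $K_u,K'_u\in\cC_{c-1}$ by the triangles
\[
K_u\to A_u\to E_u[c],\qquad F_u\to A_u\to K'_u .
\]
The $F_u$ form the dual exceptional sequence:
$\RHom(F_u,E_v[l(v)])=\CC^{\delta_{uv}}$. All these exceptional objects are
$G$-equivariant (\cite{Po}, lemma 2.2), so their cohomology sheaves are
homogeneous vector bundles.

\emph{Step 1. $E_u\in D^{\ge0}$ and $F_u\in D^{\le0}$.} We use ascending
induction on $c=l(u)$. By (\ref{dual}), $K_u$ is an iterated extension of the
objects
\[
\RHom(F_v,A_u)\otimes E_v[l(v)],\qquad l(v)<c .
\]
These lie in $D^{\ge1-c}$. Hence $E_u\in D^{\ge0}$. Similarly, $K'_u$ is an
iterated extension of the objects
\[
\RHom(A_u,E_v[l(v)])^\vee\otimes F_v,\qquad l(v)<c .
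\]
The sheaf $A_u$ is supported in codimension $c$, and $E_v\in D^{\ge 0}$ has
locally free cohomology. So $\RHom(A_u,E_v)$ lives in degrees $\ge c$. Thus
$K_u'\in D^{\le-1}$ and $F_u\in D^{\le0}$.

\emph{Step 2. $E_u\in D^{\le0}$ and $F_u\in D^{\ge0}$, and $\RHom(E_v,E_u)$ is
concentrated in degree $0$ for $l(v)\ge l(u)$.} Now we use descending induction
on $c=l(u)$. Put $J_v=F_v\otimes\omega_X[d-l(v)]$. Serre duality gives
$\RHom(E_u,J_v)=\CC^{\delta_{uv}}$. Complete a nonzero map $E_u\to J_u$ to a
triangle
\[
N\to E_u\to J_u .
\]
Then $N$ lies in $\cC_c^\perp$. This category is generated by the $E_v$ with
$l(v)>c$, and also by the corresponding $J_v$.

By (\ref{dual}), $N$ is an iterated extension of the
$\RHom(E_v,E_u)\otimes J_v$ with $l(v)>c$. By step 1 and the inductive
hypothesis, these lie in $D^{\ge c+1-d}$. Hence $J_u\in D^{\ge c-d}$, that is,
$F_u\in D^{\ge0}$.

The object $N$ is also an iterated extension of the $V_v\otimes E_v$ with
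$l(v)>c$, where
\[
V_v^\vee=\RHom(N,J_v)=\RHom(F_u,F_v)[c-l(v)+1].
\]
The right-hand side lives in degrees $\ge0$, so $V_v$ lives in degrees $\le0$.
Therefore $N\in D^{\le0}$. Since $J_u\in D^{\le0}$, we get $E_u\in D^{\le0}$.

Finally let $l(v)>c$. The second description of $N$ and the inductive
hypothesis show that $\RHom(E_v,E_u)=\RHom(E_v,N)$ lives in degrees $\le0$. It
also lives in degrees $\ge0$, because $E_u$ and $E_v$ are sheaves.
\end{proof}

\subsection{Point-hyperplane flags}

\begin{theorem}
Let $X=\mathrm{Flag}(1,n-1;n)$ with $n\ge3$. The structure sheaves of the
Schubert varieties satisfy the hypothesis of theorem \ref{crit}. Hence their
semi-orthonormalization is a complete strong exceptional sequence of
homogeneous vector bundles, in which the bundles belonging to Schubert
varieties of equal dimension are mutually orthogonal.
\end{theorem}

\begin{proof}
Put $m=n-2$, so that $d=2m+1$. Let $\cR_1\subset\cR_{n-1}\subset\cO^n$ be the
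tautological flag, and
$\cO(a,b)=\cR_1^{-a}\otimes(\cO^n/\cR_{n-1})^{b}$. Then
$\omega_X=\cO(-m-1,-m-1)$. The variety $X$ is a $\PP^m$-bundle in two ways, so
\begin{equation}\label{acyc}
R\Gamma(\cO(a,b))=0\quad\text{if}\quad -m\le a\le-1\quad\text{or}\quad
-m\le b\le-1 .
\end{equation}
For a fixed flag $V_\bullet$, the Schubert varieties are the loci
$\{\cR_1\subset V_i,\ V_j\subset\cR_{n-1}\}$ with $j\neq i-1$. There are two
kinds.
\begin{itemize}
\item For each $(a,b)$ with $a,b\ge0$ and $a+b\le m$, there is a complete
intersection of $a$ divisors of type $(1,0)$ and $b$ divisors of type $(0,1)$.
\item For each $(p,q)$ with $p,q\ge0$ and $p+q\le m$, there is a product
$\PP^p\times\PP^q$ of linear spaces.
\end{itemize}

\emph{The case $c\le m$.} Koszul resolutions give
$\cC_c=\langle\cO(-a,-b)\mid a,b\ge0,\ a+b\le c\rangle$. By (\ref{acyc}), the
bundles with $a+b=c$ are mutually orthogonal and lie in $\cC_{c-1}^\perp$. So
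$\cC_c/\cC_{c-1}$ is semisimple.

\emph{The case $c\ge m+2$.} Let $X^u=\PP^p\times\PP^q$ with $p+q\le m-1$. The
bundle $\cO(p+1,q+1)$ is left orthogonal to $\cC_m$, by (\ref{acyc}). It is
left orthogonal to $\cO_{\PP^{p'}\times\PP^{q'}}$ whenever $p'>p$ or $q'>q$,
but not to $A_u$. So it generates the quotient
${}^\perp\cC_{\prec u}/{}^\perp\cC_{\preceq u}\simeq D(\mathrm{pt})$. By
descending induction on $u$,
\[
{}^\perp\cC_{c-1}=\langle\cO(p+1,q+1)\mid p,q\ge0,\ p+q\le d-c\rangle .
\]
Again by (\ref{acyc}), the category
$\cC_c/\cC_{c-1}\simeq{}^\perp\cC_{c-1}/{}^\perp\cC_c$ is semisimple.

\emph{The case $c=m+1$.} Here $\cC_{m+1}/\cC_m$ is the quotient of $D(X)$ by
the subcategory generated by $\cC_m$ and
$\cC_{m+1}^\perp={}^\perp\cC_{m+1}\otimes\omega_X$. After twisting by
$\cO(m,m)$, this subcategory becomes
\[
\mathcal{K}=\langle\cO(a,b)\mid0\le a,b\le m\rangle .
\]
We show that $\mathcal{K}^\perp$ is generated by the mutually orthogonal
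exceptional bundles
\[
T_i=\cR_1\otimes\textstyle\bigwedge^i(\cR_{n-1}/\cR_1),\qquad0\le i\le m .
\]
Apply Bott's theorem with $\varrho=(n-1,\dots,0)$. The bundle $T_i(-a,-b)$ has
weight $(-b;1^i,0^{m-i};a+1)$. For $0\le a,b\le m$, adding $\varrho$ gives $n$
integers in $[1,n-1]$. Two of them coincide, so $T_i\in\mathcal{K}^\perp$. The
summands of $T_i^\vee\otimes T_j$ have weights $(0;1^x,0^{m-x-y},(-1)^y;0)$
with $x-y=j-i$, each occurring at most once. They are acyclic unless $x=y=0$.
So the $T_i$ are exceptional and mutually orthogonal.

For generation, consider the exact sequence
\[
0\to T_i\to\textstyle\bigwedge^{i+1}\cR_{n-1}\to
\bigwedge^{i+2}\cR_{n-1}(1,0)\to\dots\to
\bigwedge^{n-1}\cR_{n-1}(m-i,0)\to0 .
\]
The bundle $\bigwedge^j\cR_{n-1}$ lies in $\langle\cO,\dots,\cO(0,j)\rangle$.
So all terms except the first and the last lie in $\mathcal{K}$. The last is
$\cO(m-i,-1)$. Thus $\mathcal{K}$ and the $T_i$ generate all $\cO(a,b)$ with
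$0\le a\le m$ and $-1\le b\le m$. These generate $D(X)$ by Orlov's theorem on
projective bundles (\cite{Boe}, cor.~3.1.2).
\end{proof}

\begin{remark}
For structure sheaves, the hypothesis of theorem \ref{crit} fails on the
Grassmannian of isotropic planes in a symplectic space $V$ of dimension at
least $6$. Let $\cR$ be the tautological subbundle. Here
$\cC_1=\langle\cO(-1),\cO\rangle$. The two Schubert varieties of codimension
two have a Koszul and a Hilbert--Burch resolution. Modulo $\cC_1$, these
identify their structure sheaves with shifts of $\cR$ and $\cR(-1)$. The
bundle $\cR(-1)$ lies in $\cC_1^\perp$. The projection of $\cR$ to
$\cC_1^\perp$ is the cone of $V\otimes\cO(-1)\to\cR$, which is
$\cR^\perp(-1)[1]$. The inclusion $\cR\subset\cR^\perp$ shows that the two
projections are not orthogonal. I do not know whether $\mathfrak{M}(X)$
contains a strong sequence of vector bundles for every $X=G/P$.
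\end{remark}

\end{document}
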